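\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}

\newcommand{\INPUT}{\item[\textbf{Input:}]}
\newcommand{\OUTPUT}{\item[\textbf{Output:}]}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Explicit Rank-Restricted Isometries\\ by Atomic Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Recht, Fazel, and Parrilo introduced the rank-restricted isometry property and showed that random operators have it.
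The property underlies the guarantees for nuclear norm minimization and for greedy algorithms such as ADMiRA.
To our knowledge, no explicit operator with this property was known to save even a small power of the dimension.
We construct such operators in deterministic polynomial time.
For every $\gamma>0$, our operator is a near isometry on all $m\times n$ matrices of rank $r$ and takes at most $m^{\gamma}rn$ measurements, provided that $n\geq m^{C(\gamma)}$.
At least $rn$ measurements are necessary.
For $n\times n$ matrices of rank up to $n^{\zeta}$ we obtain $n^{2-\zeta}$ measurements, where $\zeta>0$ is an absolute constant.
The analysis lets the atoms of a matrix play the part of the support of a vector.
As an application, we derandomize the Hayden--Winter counterexamples to additivity in polynomial dimension.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A low-rank matrix can be recovered stably from few linear measurements when the measurement operator nearly preserves the norm of every low-rank matrix.
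This condition is the rank-restricted isometry property (R-RIP) of Recht, Fazel, and Parrilo \cite{rfp}.
It is the hypothesis of their guarantee for nuclear norm minimization, and of the guarantee of Lee and Bresler \cite{lb} for the greedy algorithm ADMiRA.

The problem of constructing such an operator can be stated as follows, for $m\leq n$ and a small $\delta>0$:
\begin{equation*}
\text{P1:}\quad
\begin{array}{l}
\text{find an explicit } \A:\C^{m\times n}\to\C^p,\ p \text{ small, with}\\[1mm]
\big|\norm{\A X}_2^2-\norm{X}_F^2\big|\leq\delta\norm{X}_F^2 \text{ if } \rank(X)\leq r.
\end{array}
\end{equation*}
The identity has $p=mn$.
Every solution has $p\geq rn$, because it is injective on the matrices supported on $r$ given rows.

Randomness closes this gap.
Cand\`es and Plan \cite{cp} showed that $O(rn)$ Gaussian measurements suffice, and Liu \cite{liu} obtained the same order for random Pauli measurements, up to logarithmic factors.
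However, no efficient way is known to check a given draw.

The vector counterpart of P1 was posed by Tao \cite{tao}.
With $p$ rows, coherence gives restricted isometries of order about $\sqrt p$.
Bourgain \textit{et al.} \cite{bdfkk} first passed this barrier, and K\"ummerle and Mixon \cite{km} recently reached order $p^{2/3-o(1)}$.
These results concern a finite dictionary and do not apply to rank.

Less is known for matrices.
Forbes and Shpilka \cite{fs} gave $4nr$ explicit measurements that determine every matrix of rank $r$, but without control of the norm.
Anticommuting matrices give good norm estimates, but require $n$ exponential in $m$.
Exhaustive search on a small block saves only a logarithmic factor.
For $r=1$, P1 asks for a randomizing map in the operator norm, in the sense of Hayden, Leung, Shor, and Winter \cite{hlsw}.
The explicit maps of Ambainis and Smith \cite{as} randomize in the weaker trace norm.
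We know of no earlier explicit solution with $p\leq m^{1-\zeta}n$ for a fixed $\zeta>0$ and $n$ polynomial in $m$, even for $r=1$.

In this paper, we solve P1 with $p\leq m^\gamma rn$ for every fixed $\gamma>0$, whenever $n$ exceeds a fixed power of $m$.
Thus about $r$ measurements per column suffice in place of $m$, and the dependence on $r$ is linear.
For square matrices we obtain a polynomial saving, but we do not reach the optimal order.

We adopt the view of Lee and Bresler \cite{lb} that a set of rank-one atoms is the matrix version of a support.
They used it to design a decoder, and we use it to describe our analysis of the measurements.
We borrow two ideas from pseudorandomness.
Indyk \cite{indyk}, followed by Fawzi, Hayden, and Sen \cite{fhs}, combined unbiased bases with extractors to spread a vector over its coordinates.
Raz \cite{raz} and Rao \cite{rao} used condensers with a constant number of outputs to run an extractor from a weak seed.
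Proposition~\ref{prop:balance} below is an operator norm relative of Rao's argument.

\section{Vector vs Matrix}
\label{sec:vm}

\subsection{Preliminaries}

We write $X^H$ for the Hermitian transpose, $\norm{X}$ for the operator norm, and $\preceq$ for the semidefinite order.
The symbol $\avg$ denotes a uniform average, and logarithms are binary.
We identify $\C^{a\times t}$ with $\C^a\otimes\C^t$.
When $N$ is a power of two, $[N]$ is the set of strings of $\log N$ bits, with addition and inner product modulo two.

An object is \emph{explicit} if a deterministic algorithm computes it in time polynomial in its dimensions.

\subsection{Atomic Decomposition}

An \emph{atom} is a rank-one matrix of unit Frobenius norm.
The singular value decomposition $X=\sum_{k\leq r}\sigma_ku_kv_k^H$ writes $X$ as a combination of orthonormal atoms \cite{lb}.
We use two consequences.

First, atoms can be sorted by their coefficients and treated in dyadic groups, like the entries of a vector.
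This will show that, in most of several fixed bases, $X$ is close to a matrix whose left factor has only short rows.

Second, every column of $X$ lies in the same space $\mathrm{span}(u_1,\ldots,u_r)$.
Hence the position of a column can serve as the seed of a pseudorandom operator applied to that column.
All seeds are tested against one subspace, so very few of them fail, and using many seeds costs no extra measurements.

\begin{remark}
The direct analogue of the coherence bound is of no use here.
Normalize $\tr(\A^*\A)=mn$ and let $G=\A^*\A-I$.
The error on an atom $uv^H$ is a bilinear form in $uu^H$ and $vv^H$, whose $m^2\times n^2$ matrix has the same entries as $G$.
Since $\norm{G}_F^2\geq mn(mn/p-1)$, that matrix has operator norm at least one as soon as $p\leq mn/2$.
\end{remark}

\subsection{Pseudorandom Ingredients}

We rely on four published results.
A distribution has min-entropy at least $k$ if all its probabilities are at most $2^{-k}$.
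Closeness of distributions refers to total variation distance.

\textbf{F1 (unbiased bases \cite{wf}).}
For $N$ a power of two, there are explicit $N\times N$ unitaries $B_d^N$, $d\in[N]$, such that all entries of $B_d^N(B_{d'}^N)^H$ have modulus $N^{-1/2}$ when $d\neq d'$.
We call such a family \emph{unbiased}.
Tensor products of unbiased families, with the same $d$ in each factor, are unbiased.

\textbf{F2 (extractors \cite{guv}).}
For all $k\leq\ell$ and $\varepsilon>0$, there is a polynomial time map $\mathrm{Ext}(c,e)$ with the following property.
The input $c$ has $\ell$ bits, the input $e$ has $O(\log(\ell/\varepsilon))$ bits, and the output has at least $k/2$ bits.
If $c$ has min-entropy at least $k$ and $e$ is uniform and independent of $c$, the output is $\varepsilon$-close to uniform.
We write the bound on the length of $e$ as $\frac1{2\theta}\log(\ell/\varepsilon)$, where $1/\theta\geq2$ is an integer.
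This fixes an absolute constant $\theta$.

\textbf{F3 (condensers with constant seed \cite{raz}, building on \cite{bkssw}).}
For all constants $\xi,\varepsilon>0$ there is a constant $T$ such that, for all large $\nu$, there are $T$ polynomial time maps from $\nu$ bits to $\nu'$ bits, with $\Omega(\nu)\leq\nu'\leq\nu$, and with the following property.
If the input has min-entropy at least $\xi\nu$ and the map is chosen uniformly, the output is $\varepsilon$-close to having min-entropy at least $(1-\xi)\nu'$.

\textbf{F4 (matrix Khintchine inequality; see \cite{mjcft}).}
For Hermitian matrices $Z_x$, independent uniform signs $\epsilon_x$, and an integer $k\geq1$,
\begin{equation*}
\mathbb{E}\,\tr\Big(\sum_x\epsilon_xZ_x\Big)^{2k}\leq(2k)^k\,\tr\Big(\sum_xZ_x^2\Big)^k .
\end{equation*}

\section{Algorithm}
\label{sec:algorithm}

The operator $\A$ is a composition of a bounded number of compression steps.
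We describe one step $\Phi$, which acts on $a\times t$ matrices and divides the dimension by a factor $u$.

\textit{Parameters.}
Fix $\rho\in(0,1]$.
Let $a$ and $r$ be powers of two with $g=a/r\geq a^\rho$.
Throughout, $a$ is large in terms of $\rho$, and implied constants may depend on $\rho$.
Proposition~\ref{prop:labels} supplies a constant $T=T(\rho)$, a power of two $E$, and \emph{labels} $\pi_1,\ldots,\pi_T:[a]\to[E]$.
Put
\begin{equation*}
L=u^{8+2/\theta},\qquad D=L/u,\qquad Q=(u^2L)^{4/\theta}.
\end{equation*}
Then $DQ=u^\kappa$ for an absolute constant $\kappa$.
Let $\beta=1/(20\kappa)$, and let $u$ be the largest power of $2^T$ not exceeding $g^\beta$.
Then
\begin{equation}
g^{\beta/2}\leq u\leq g^\beta,\qquad 4DQ\leq g^{1/10}.
\label{eq:sizes}
\end{equation}
Set $q=Q^{1/T}$ and $a_0=a/Q$, and restrict the labels to $[a_0]$.
Rows are indexed by pairs $(x,z)\in[a_0]\times[Q]$.
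We identify $[Q]$ both with $[q]^T$ and with $[\sqrt Q]^2$.

Choose a large integer constant $C_0$, and then a larger one $C_1$.
Put $t_0=a^{C_0}$, $w=t_0L$, and
\begin{equation*}
t_b=a^{C_19^{b-1}}\ (1\leq b\leq T+1),\qquad t=t_1\cdots t_{T+1}\,w .
\end{equation*}
An $a\times t$ matrix consists of $a\times w$ \emph{slices}, indexed by \emph{seeds} $c=(c_1,\ldots,c_{T+1})$ with $c_b\in[t_b]$.

Proposition~\ref{prop:tables} supplies \emph{tables} of functions $f^b_{c_b,e}$, for $0\leq b\leq T+1$ and $c_b\in[t_b]$, of the following sizes.
\begin{center}
\begin{tabular}{c|c|c|c}
\hline
$b$ & domain & codomain & range of $e$\\\hline\hline
$0$ & $[u^6]$ & $[a_0^2]$ & $[u^{2/\theta}]$\\
$1,\ldots,T$ & $[a_0]$ & $[q]$ & $[E]$\\
$T+1$ & $[\sqrt Q]$ & $[L]$ & $[\sqrt Q]$\\\hline
\end{tabular}
\end{center}

\textit{Mixers.}
Let $P_k$, $k\in[a_0^2]$, be the Pauli unitaries on $\C^{a_0}$.
They satisfy $\avg_kP_k^HMP_k=(\tr M/a_0)I$ for every $M$.
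Write $j\in[L]$ as $j=(d,e,i)\in[u^2]\times[u^{2/\theta}]\times[u^6]$.
Let $R_{d,c_0}$ be the projection onto column $c_0$ of $(B_d^{t_0})^H$, and define the unitaries
\begin{equation*}
W_j=\sum_{c_0\in[t_0]}P_{f^0_{c_0,e}(i)}\otimes R_{d,c_0}.
\end{equation*}
Regard $Z\in\C^{a_0\times w}$ as a list $(Z^{(j)})_{j\in[L]}$ of vectors in $\C^{a_0}\otimes\C^{t_0}$.
For $s\in[L]$, the \emph{mixer} $\Lambda_s$ is
\begin{equation*}
\Lambda_sZ=\sum_{j\in[L]}(-1)^{s\cdot j}\,W_j^HZ^{(j)} .
\end{equation*}

\begin{algorithm}
\caption{Compression step $\Phi$}
\label{alg:step}
\begin{algorithmic}[1]
\INPUT $X\in\C^a\otimes\C^{t_1}\otimes\cdots\otimes\C^{t_{T+1}}\otimes\C^w$
\OUTPUT $\Phi X\in\C^{at/u}$
\FOR{$d\in[D]$}
\STATE $X_d\leftarrow(B_d^a\otimes B_d^{t_1}\otimes\cdots\otimes B_d^{t_{T+1}}\otimes I)X$
\label{st:basis}
\FOR{each seed $c$ and each $y=(e,i)\in[Q]$}
\STATE $h_c(x)\leftarrow\big(f^b_{c_b,\pi_b(x)}(x)\big)_{b=1}^T$ for $x\in[a_0]$
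\label{st:hash}
\STATE $Z_y\leftarrow$ the rows $(x,y+h_c(x))$, $x\in[a_0]$, of slice $c$ of $X_d$
\label{st:block}
\STATE output $D^{-1/2}\Lambda_sZ_y$, where $s=f^{T+1}_{c_{T+1},e}(i)$
\label{st:mix}
\ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:step} defines the linear map $\Phi$.
It makes $D$ copies of the input and compresses each by $L$, so the output has dimension $at/u$.
We write $\Gamma_c$ for the map that Steps~\ref{st:hash}--\ref{st:mix} apply to slice $c$, over all $y$ and without the factor $D^{-1/2}$.

Step~\ref{st:basis} puts all but $O(1/D)$ of the energy in a favorable position.
Steps~\ref{st:hash} and \ref{st:block} divide that part evenly among $Q$ blocks of rows.
The signs in Step~\ref{st:mix} then cancel its cross terms.
The remaining energy needs a worst-case bound.
An arbitrary compression by $L$ could amplify it by $L$, which is too much.
The mixers amplify a low-rank matrix by only $O(L/u^2)$, which is much less than $D$.

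\section{Main Results: Performance Guarantee}

\subsection{Rank-Restricted Isometry Property (R-RIP)}

Let $\delta_r(\A)$ be the least $\delta$ for which the inequality in P1 holds.
If a matrix is cut into rectangular blocks, each block has no larger rank.
Hence applying operators with $\delta_r\leq\delta$ to the blocks separately again gives an operator with $\delta_r\leq\delta$.
Blocks may be padded with zeros.

\subsection{Performance Guarantee}

\begin{theorem}
\label{thm:step}
Fix $\rho\in(0,1]$.
For all sufficiently large $a$, the operator $\Phi:\C^{a\times t}\to\C^{at/u}$ of Section~\ref{sec:algorithm} is explicit, has $t\leq a^{O(1)}$, and satisfies $\delta_r(\Phi)\leq u^{-1/3}$.
\end{theorem}

The exponent $\beta$ in (\ref{eq:sizes}) does not depend on $\rho$.
This allows us to iterate until almost all the redundancy is gone.

\begin{theorem}
\label{thm:main}
For every $\gamma\in(0,1)$ there are $C,\zeta>0$ with the following property.
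For all sufficiently large $m$, all $n\geq m^C$, and all $r\geq1$, there is an explicit $\A:\C^{m\times n}\to\C^p$ with
\begin{equation*}
p\leq m^\gamma rn,\qquad \delta_r(\A)\leq m^{-\zeta}.
\end{equation*}
\end{theorem}

Both theorems are proved in Section~\ref{sec:proofs}.

\begin{corollary}
\label{cor:square}
There is an absolute constant $\zeta>0$ such that, for all large $n$, an explicit $\A:\C^{n\times n}\to\C^p$ has $p\leq n^{2-\zeta}$ and $\delta_r(\A)\leq n^{-\zeta}$ for all $r\leq n^\zeta$.
\end{corollary}

\begin{IEEEproof}
Apply Theorem~\ref{thm:main} with $\gamma=1/3$, $m=\lfloor n^{1/C}\rfloor$, and rank $\lfloor m^{1/3}\rfloor$ to each of $\lceil n/m\rceil$ blocks of rows.
The total number of measurements is at most $2n^2m^{-1/3}$.
\end{IEEEproof}

\subsection{Relationship with ADMiRA and Quantum Channels}

Theorem~\ref{thm:main}, applied with rank $7r$, gives the assumption $\delta_{7r}(\A)\leq0.043$ of \cite{lb} for large $m$.
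Thus the guarantee for ADMiRA holds for an explicit operator with at most $7m^\gamma rn$ measurements.

The upper half of the R-RIP has a consequence beyond recovery.
A subspace $\mathcal{S}\subset\C^{m\times n}$ defines a quantum channel $\mathcal{N}$ that sends a unit vector $Y\in\mathcal{S}$ to $YY^H$.
For $\alpha>1$, let $H_\alpha(\mathcal{N})$ be the minimum of $(1-\alpha)^{-1}\log\tr M^\alpha$ over its outputs $M$.
Hayden and Winter \cite{hw} used random subspaces to show that $H_\alpha$ fails to be additive by the largest possible margin.
Constructive failures of additivity appear in \cite{ghp} for $\alpha>2$ and in \cite{dl} for $\alpha>1$.
We obtain nearly the full margin explicitly, in polynomial dimension.

\begin{corollary}
\label{cor:channel}
Fix $\alpha>1$ and $\varepsilon>0$.
For all large $m$ there is an explicit $\mathcal{S}\subset\C^{m\times n}$, with $n\leq m^{O(1)}$, whose channel and its complex conjugate satisfy
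\begin{align*}
H_\alpha(\mathcal{N})=H_\alpha(\overline{\mathcal{N}})&\geq(1-\varepsilon)\log m,\\
H_\alpha(\mathcal{N}\otimes\overline{\mathcal{N}})&\leq\log m+O(1).
\end{align*}
\end{corollary}

\begin{IEEEproof}
Take $\A$ from Theorem~\ref{thm:main} with $r=\lceil m^{1/\alpha}\rceil$ and $\delta_r\leq1/2$, and let $G=\A^*\A$.
Testing on matrix units gives $\tr\,G\geq mn/2$.
Cutting a matrix into blocks of $r$ rows gives $\norm{G}\leq3m/r$.
Let $\mathcal{S}$ be spanned by the eigenvectors of $G$ with eigenvalue at least $mn/(4p)$.
Since $\rank(G)\leq p$, the other eigenvalues sum to at most $mn/4$.
Hence $\dim\mathcal{S}\geq rn/12$.

The projection onto $\mathcal{S}$ is at most $(4p/mn)G$.
So $|\langle X,Y\rangle|^2\leq s:=6rm^{\gamma-1}$ for all unit $Y\in\mathcal{S}$ and all unit $X$ of rank at most $r$.
Maximizing this correlation over $X$, as in \cite{lb}, shows that the $r$ largest eigenvalues of $YY^H$ sum to at most $s$.
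Therefore
\begin{equation*}
\tr(YY^H)^\alpha\leq s^\alpha+(s/r)^{\alpha-1}=O(m^{1-\alpha+\alpha\gamma}).
\end{equation*}
By convexity the same bound holds for mixed inputs, and the first claim follows for small $\gamma$.

By \cite{hw}, the output of $\mathcal{N}\otimes\overline{\mathcal{N}}$ on the maximally entangled state has an eigenvalue at least $\dim\mathcal{S}/(mn)$, for any subspace $\mathcal{S}$.
Its entropy is thus at most $\frac{\alpha}{\alpha-1}\log(12m/r)\leq\log m+O(1)$.
\end{IEEEproof}

\section{Properties of the Construction}
\label{sec:proofs}

\subsection{Atoms in Unbiased Bases}

We begin with a form of the standard uncertainty principle.

\begin{proposition}
\label{prop:unc}
Let $B_d$, $d\in[D]$, be unbiased on $\C^N$.
Let $\Pi_d$ be coordinate projections of rank at most $s$.
If $U$ has $k$ orthonormal columns, then
\begin{equation*}
\sum_d\norm{\Pi_dB_dU}_F^2\leq k+\sqrt k\,Ds/\sqrt N .
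\end{equation*}
In particular, $\norm{\sum_dB_d^H\Pi_dB_d}\leq1+Ds/\sqrt N$.
\end{proposition}

\begin{IEEEproof}
Stack the selected rows of all the $B_d$ into a matrix $B$.
Then $BB^H=I+\Delta$ with $\norm{\Delta}_F\leq Ds/\sqrt N$.
The left side equals $\norm{BU}_F^2$, which is at most the sum of the $k$ largest eigenvalues of $B^HB$.
That sum is at most $k+\sqrt k\norm{\Delta}_F$.
\end{IEEEproof}

\begin{definition}
A matrix $F\in\C^{a\times r}$ is \emph{flat} if $\norm{F}\leq1$ and every row has squared norm at most $4D/\sqrt g$.
\end{definition}

\begin{proposition}
\label{prop:flat}
Let $X\in\C^{a\times t}$ have rank at most $r$ and $\norm{X}_F=1$, and let $J=1+\log r$.
There are flat matrices $F_d$ and a matrix $Y$ with $\norm{Y}_F^2=J$ such that
\begin{equation*}
\sum_{d\in[D]}\norm{B_d^aX-F_dY}_F^2\leq4 .
\end{equation*}
\end{proposition}

\begin{IEEEproof}
Write $X=U\Sigma V^H$ with $r$ atoms and $\sigma_1\geq\cdots\geq\sigma_r\geq0$.
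For $0\leq l<J$, let $U_l$ consist of the columns of $U$ with index in $[2^l,2^{l+1})$.
In $B_d^aU_l$, set to zero the $s_l=\lfloor\sqrt{a2^l}/D\rfloor$ longest rows.
Each remaining row has squared norm at most $2^l/(s_l+1)\leq D\sqrt{2^l/a}$.

Place these $J$ matrices side by side to form $\widetilde U_d$.
Then $\norm{\widetilde U_d}^2\leq J$, and each row of $\widetilde U_d$ has squared norm at most $4D\sqrt{r/a}$.
Hence $F_d=\widetilde U_d/\sqrt J$ is flat.
Put $Y=\sqrt J\,\Sigma V^H$.

By Proposition~\ref{prop:unc}, the rows deleted from group $l$ have total squared norm at most $2^{l+1}$, summed over $d$.
So the total error is at most $\sum_l2^{l+1}\sigma_{2^l}^2\leq4\sum_k\sigma_k^2=4$.
\end{IEEEproof}

\subsection{Tables and Labels}

\begin{definition}
A \emph{test} for functions $f:[N]\to[N']$ consists of Hermitian matrices $Z_x(s)$ of a common size, for $x\in[N]$ and $s\in[N']$, and a number $v$ such that $\sum_xZ_x(f(x))^2\preceq v^2I$ for every $f$.
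A function $f$ \emph{passes} the test if
\begin{equation*}
\Big\Vert\sum_x\big(Z_x(f(x))-\avg_sZ_x(s)\big)\Big\Vert\leq uv .
\end{equation*}
\end{definition}

The next proposition uses an extractor as a sampler, following Zuckerman \cite{zuck}.

\begin{proposition}
\label{prop:tables}
Fix a constant $A$ and an integer constant $C'$ that is large in terms of $A$.
Let $N,N'\leq a^2$ and $E'\in[a^{1/A},a]$ be powers of two, let $u\geq a^{1/A}$, and put $t'=a^{C'}$.
For large $a$ there are explicit functions $f_{c,e}:[N]\to[N']$, for $c\in[t']$ and $e\in[E']$, with the following property.
Given any collection of at most $a$ tests with matrices of size at most $a^A$, call $c$ \emph{exceptional} if $f_{c,e}$ fails some test for more than $E'^{\,1-\theta}$ values of $e$.
Then at most $t'^{\,1/8}$ values of $c$ are exceptional.
\end{proposition}

\begin{IEEEproof}
Choose a constant $k$ with $a^A(8k/u^2)^k\leq a^{-2}$ for large $a$.
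Polynomials of degree less than $2k$ over the field with $a^2$ elements give a family of functions $f$ with $2k$-wise independent uniform values.
The family is indexed by $4k\log a$ bits.

For one test, the $2k$-th trace moment of the centered sum is the same as under full independence.
By symmetrization and F4, it is at most $a^A(8kv^2)^k$.
Markov's inequality and a union bound show that at most a fraction $1/a$ of the family fails some test.

Apply F2 with $\ell=\log t'$, min-entropy $\lfloor\ell/8\rfloor$, and $\varepsilon=E'^{-\theta}/2$.
For large $a$, the input $e$ needs at most $\log E'$ bits.
For large $C'$, the output has at least $4k\log a$ bits.
Let $f_{c,e}$ be the function indexed by the first $4k\log a$ bits of $\mathrm{Ext}(c,e)$.

Suppose that more than $t'^{\,1/8}$ values of $c$ are exceptional, and choose $c$ uniformly among them.
Then $f_{c,e}$ fails with probability greater than $E'^{-\theta}\geq1/a+\varepsilon$, contrary to F2.
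\end{IEEEproof}

The functions do not depend on the tests, so the tests below may depend on the unknown matrix.
The tests for table $0$ have size at most $a$, which determines $C_0$.
The others have size at most $aw$, which then determines $C_1$.
We take $C_0,C_1\geq4$.

\begin{proposition}
\label{prop:labels}
Let $\eta=\theta/8$.
There are a constant $T=T(\rho)$, a power of two $E$ with $a^{\Omega(1)}\leq E\leq a^{\rho/10}$, and explicit maps $\pi_1,\ldots,\pi_T:[a]\to[E]$ with the following property.
For any sets $\mathcal{B}_b\subset[E]$ of size at most $E^{1-\theta}$, at most $a^{\rho/10}$ elements $x$ satisfy $\pi_b(x)\in\mathcal{B}_b$ for more than $\eta T$ indices $b$.
\end{proposition}

\begin{IEEEproof}
Apply F3 with $\nu=\log a$, $\xi=\theta\rho/40$, and $\varepsilon=\eta/2$.
Keep the first $\log E=\min(\nu',\lfloor\rho\nu/10\rfloor)$ output bits.
Truncation does not increase the difference between length and min-entropy, and $\xi\nu'\leq(\theta/2)\log E$.
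So for any input of min-entropy at least $\xi\nu$, the output is $\eta/2$-close to a distribution with probabilities at most $E^{\theta/2-1}$.
It therefore lies in $\bigcup_b\mathcal{B}_b$ with probability at most $\eta/2+TE^{-\theta/2}<\eta$.
If the claim failed, the uniform distribution on the offending $x$ would violate this bound.
\end{IEEEproof}

\subsection{The Worst-Case Bound}

\begin{proposition}
\label{prop:mixer}
The mixers satisfy $\avg_s\Lambda_s^H\Lambda_s=I$ and $\norm{\Lambda_s}^2\leq L$.
Moreover, for every seed $c$ and every $Z\in\C^{a\times w}$ of rank at most $r$,
\begin{equation}
\norm{\Gamma_cZ}_2^2\leq5Lu^{-2}\norm{Z}_F^2 .
\label{eq:worst}
\end{equation}
\end{proposition}

\begin{IEEEproof}
Block $(j,j')$ of $\Lambda_s^H\Lambda_s$ is $(-1)^{s\cdot(j+j')}W_jW_{j'}^H$, and $\Lambda_s\Lambda_s^H=LI$.
This proves the first two claims.

The blocks $Z_y$ partition the rows of $Z$ and have rank at most $r$.
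So it suffices to bound $\norm{\Lambda_s(\Pi\otimes I)}^2$ for a projection $\Pi$ of rank at most $r$ on $\C^{a_0}$.
This quantity equals $L\norm{\avg_jW_j^H(\Pi\otimes I)W_j}$.

Apply to table $0$ the test $Z_i(k)=u^{-6}P_k^H\Pi P_k$, with $v=u^{-3}$.
A passing function $f$ satisfies
\begin{equation*}
\avg_iP_{f(i)}^H\Pi P_{f(i)}\preceq(r/a_0+u^{-2})I\preceq2u^{-2}I,
\end{equation*}
since $r/a_0=Q/g\leq u^{-2}$ by (\ref{eq:sizes}).
If $c_0$ is not exceptional, at most a fraction $u^{-2}$ of the values $e$ fail.
The average over $(e,i)$ is then at most $3u^{-2}I$.
For $c_0$ in the exceptional set $\mathcal{E}$, it is at most $I$.
Thus
\begin{equation*}
\avg_jW_j^H(\Pi\otimes I)W_j\preceq3u^{-2}I+I\otimes\avg_{d\in[u^2]}\sum_{c_0\in\mathcal{E}}R_{d,c_0}.
\end{equation*}
Since $|\mathcal{E}|\leq t_0^{1/8}$, Proposition~\ref{prop:unc} bounds the norm of the last term by $2u^{-2}$.
\end{IEEEproof}

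\subsection{The Bound for Regular Seeds}

Fix a flat matrix $F$.
For its row $\varphi$ with index $(x,z)$, let $M_{x,z}=\varphi^H\varphi$.
For a set $\Omega$ of rows, let $M(\Omega)=\sum_{(x,z)\in\Omega}M_{x,z}$.
Flatness and (\ref{eq:sizes}) give
\begin{equation}
\sum_{x,z}M_{x,z}\preceq I,\qquad \Big\Vert\sum_zM_{x,z}\Big\Vert\leq g^{-2/5}\ \text{ for all }x.
\label{eq:rows}
\end{equation}

We assign tests to the tables $b=1,\ldots,T$ in order.
The tests for table $b$ depend on $c_1,\ldots,c_{b-1}$.
Given also $c_b$, let $\mathcal{B}_b$ be the set of $e$ for which $f^b_{c_b,e}$ fails one of them.
Write $h_b(x)=f^b_{c_b,\pi_b(x)}(x)$ for component $b$ of $h_c(x)$.
For $G\subset\{1,\ldots,T\}$ and $y\in[q]^T$, let $\Omega(G,y)$ be the set of rows $(x,z)$ such that
\begin{equation*}
\pi_b(x)\notin\mathcal{B}_b\ \text{ and }\ z_b+h_b(x)=y_b\quad\text{for all }b\in G .
\end{equation*}
This set is determined by the seeds up to index $\max G$.

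Table $b$ receives one test for each $G\subset\{1,\ldots,b-1\}$, $y\in[Q]$, and $e\in[E]$.
In this test $Z_x(s)=0$ if $\pi_b(x)\neq e$, and otherwise
\begin{equation*}
Z_x(s)=\sum_{z:\ (x,z)\in\Omega(G,y),\ z_b+s=y_b}M_{x,z}.
\end{equation*}
By (\ref{eq:rows}) we may take $v=g^{-1/5}$.
There are at most $2^TQE\leq a$ tests.

Let $V_y\in\C^{a_0\times r}$ consist of the rows $(x,y+h_c(x))$ of $F$.

\begin{proposition}
\label{prop:balance}
If none of $c_1,\ldots,c_T$ is exceptional for its tests, then $\norm{V_y}^2\leq\mu:=Q^{\theta/4-1}$ for every $y$.
\end{proposition}

\begin{IEEEproof}
Let $G\subset\{1,\ldots,b-1\}$.
For each $e\notin\mathcal{B}_b$, the function $f^b_{c_b,e}$ passes the test $(G,y,e)$.
A uniform $s$ satisfies $z_b+s=y_b$ with probability $1/q$.
Summing over these $e$ gives
\begin{equation*}
M(\Omega(G\cup\{b\},y))\preceq q^{-1}M(\Omega(G,y))+Eug^{-1/5}I .
\end{equation*}
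Here $Eug^{-1/5}\leq ug^{-1/10}\leq1/Q$.
By induction,
\begin{equation*}
\norm{M(\Omega(G,y))}\leq q^{-|G|}+T/Q\quad\text{for all }G .
\end{equation*}

Each $\mathcal{B}_b$ has at most $E^{1-\theta}$ elements.
By Proposition~\ref{prop:labels}, for all but $g^{1/10}$ values of $x$, the row $(x,y+h_c(x))$ lies in some $\Omega(G,y)$ with $|G|\geq(1-\eta)T$.
By (\ref{eq:rows}), the other rows contribute at most $g^{-3/10}\leq1/Q$ to $\norm{V_y^HV_y}$.
Hence
\begin{equation*}
\norm{V_y}^2\leq2^T(Q^{\eta-1}+T/Q)+1/Q\leq Q^{2\eta-1}=\mu
\end{equation*}
for large $a$.
\end{IEEEproof}

Suppose that $c_1,\ldots,c_T$ are as in Proposition~\ref{prop:balance}.
Table $T+1$ then receives, for each $e\in[\sqrt Q]$, the test
\begin{equation*}
Z_i(s)=(V_{(e,i)}\otimes I_w)^H\Lambda_s^H\Lambda_s(V_{(e,i)}\otimes I_w).
\end{equation*}
Since $0\preceq Z_i(s)\preceq L\mu I$, we may take $v=L\mu Q^{1/4}$.
For other $c_1,\ldots,c_T$, table $T+1$ receives no tests.
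We call $c$ \emph{regular} for $F$ if none of $c_1,\ldots,c_{T+1}$ is exceptional.

\begin{proposition}
\label{prop:cancel}
If $c$ is regular for $F$, then for every $Y\in\C^{r\times w}$,
\begin{equation*}
\big|\norm{\Gamma_c(FY)}_2^2-\norm{FY}_F^2\big|\leq(2/u)\norm{Y}_F^2 .
\end{equation*}
\end{proposition}

\begin{IEEEproof}
Let $s_y$ be the mixer index used for block $y$.
The difference is the quadratic form, evaluated at $Y$, of
\begin{equation*}
\sum_{y=(e,i)}(V_y\otimes I)^H(\Lambda_{s_y}^H\Lambda_{s_y}-I)(V_y\otimes I).
\end{equation*}
By Proposition~\ref{prop:mixer}, the terms with a given $e$ form the centered sum of test $e$ at the function $f^{T+1}_{c_{T+1},e}$.
Each passing $e$ contributes at most $uL\mu Q^{1/4}$ to the norm.
At most $Q^{(1-\theta)/2}$ values of $e$ fail, and each contributes at most $L\mu\sqrt Q$.
Since $\theta\leq1/2$ and $Q^{\theta/4}=u^2L$, the total is at most
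\begin{equation*}
uLQ^{(\theta-1)/4}+LQ^{-\theta/4}\leq2uLQ^{-\theta/4}=2/u .
\end{equation*}
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:step}}

Explicitness and the bound on $t$ are clear from the construction.
Let $X$ have rank at most $r$ and unit norm.
Take $F_d$ from Proposition~\ref{prop:flat}.
Applying the column unitaries of Step~\ref{st:basis} to $Y$ gives matrices $Y_d$ with
\begin{equation}
\norm{Y_d}_F^2=J,\qquad\sum_d\norm{X_d-F_dY_d}_F^2\leq4 .
\label{eq:approx}
\end{equation}

We first bound the energy of $X_d$ on the seeds that are not regular for $F_d$.
For $1\leq b\leq T+1$, let $\mathcal{E}_{d,b}$ be the set of prefixes $(c_1,\ldots,c_b)$ in which $c_b$ is exceptional for $F_d$.
By Proposition~\ref{prop:tables} and the choice of $t_b$,
\begin{equation*}
|\mathcal{E}_{d,b}|\leq t_1\cdots t_{b-1}\,t_b^{1/8}\leq t_b^{1/4}.
\end{equation*}
The family $B_d^{t_1}\otimes\cdots\otimes B_d^{t_b}$ is unbiased, and $D\leq t_b^{1/4}$.
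So the operator bound in Proposition~\ref{prop:unc} shows that the energy of $X_d$ on the seeds with prefix in $\mathcal{E}_{d,b}$, summed over $d$, is at most $2$.
The energy on all irregular seeds, summed over $d$, is at most $2(T+1)$.

Let $X_d'$ equal $F_dY_d$ on the regular slices and zero on the others.
Put $\Delta_d=X_d-X_d'$.
Each regular slice of $\Delta_d$ has its columns in the range of $B_d^aU-\widetilde U_d$, in the notation of Proposition~\ref{prop:flat}.
Each other slice is a slice of $X_d$.
So all slices of $\Delta_d$ have rank at most $r$, and by (\ref{eq:approx}),
\begin{equation*}
\avg_d\norm{\Delta_d}_F^2\leq(2T+6)/D .
\end{equation*}

Let $\Gamma$ apply $\Gamma_c$ to slice $c$, for every $c$.
From (\ref{eq:worst}), $L/D=u$, and Proposition~\ref{prop:cancel}, we obtain
\begin{gather*}
\avg_d\norm{\Gamma\Delta_d}_2^2\leq5(2T+6)/u,\\
\big|\avg_d\norm{\Gamma X_d'}_2^2-\avg_d\norm{X_d'}_F^2\big|\leq2J/u .
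\end{gather*}
Now $\norm{\Phi X}_2^2=\avg_d\norm{\Gamma X_d}_2^2$ and $\norm{X_d}_F=1$.
The triangle inequality gives
\begin{equation*}
\norm{\Phi X}_2=1+O(u^{-1/2}+J/u).
\end{equation*}
Since $J\leq1+\log a$ and $u\geq a^{\rho\beta/2}$, it follows that $\delta_r(\Phi)\leq u^{-1/3}$ for large $a$. \hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:main}}

If $r>m^{1-\gamma}$, the identity suffices.
Otherwise, round $m$ and $r$ up to powers of two $a^{(0)}$ and $r^{(0)}$.
Their ratio $g^{(0)}$ is at least $m^\gamma/2$.

The key observation is that the output of a step again has few atoms.
Let $X\in\C^a\otimes\C^t\otimes\C^{n'}$ lie in $\mathcal{U}\otimes\C^t\otimes\C^{n'}$, where $\dim\mathcal{U}\leq r$.
Then $\Phi\otimes I$ acts on $n'$ blocks of rank at most $r$, so it preserves $\norm{X}_F^2$ up to a factor $1\pm u^{-1/3}$.
The output lies in $\Phi(\mathcal{U}\otimes\C^t)\otimes\C^{n'}$.
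As an $(at/u)\times n'$ matrix, it has rank at most $rt$.
Thus one step changes the parameters by
\begin{equation*}
(a,\ r,\ g)\ \longmapsto\ (at/u,\ rt,\ g/u).
\end{equation*}

Repeat while $g>m^{\gamma/2}$, taking a fresh tensor factor of the column space each time.
By (\ref{eq:sizes}), after $k$ steps $g\leq(2m)^{(1-\beta/2)^k}$.
Since $\beta$ is absolute, the number of steps is bounded in terms of $\gamma$.

By induction, the row dimension before step $k$ is at most $m^{A_k}$, where $A_k$ depends only on $\gamma$ and $k$.
Indeed, given this bound, Theorem~\ref{thm:step} applies with $\rho=\gamma/(2A_k)$ and yields $A_{k+1}$.
Every step has $a\geq m$ and $u\geq m^{\beta\gamma/4}$.
Hence the composition has $\delta_r\leq m^{-\zeta}$ for some $\zeta>0$ and all large $m$.

Let $\tau$ be the product of the values of $t$ used, so that $\tau\leq m^C$ for some $C=C(\gamma)$.
The composition maps $\C^{m\times\tau}$ to a space whose dimension is the final value of $g$ times $r^{(0)}\tau$.
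This is at most $2m^{\gamma/2}r\tau$.
For $n\geq m^C$, apply it to each of $\lceil n/\tau\rceil\leq2n/\tau$ blocks of columns.
Then $p\leq4m^{\gamma/2}rn\leq m^\gamma rn$. \hfill$\blacksquare$

\section{Implementation and Scalability}

The singular value decomposition, the flat matrices, and the tests occur only in the analysis.
The construction evaluates the maps of F1--F3 on sets of polynomial size and multiplies a bounded number of matrices.
All entries of $\A$ lie in $\mathbb{Q}(\sqrt{-1},\sqrt2)$ and can be computed exactly.
The spectral subspace in Corollary~\ref{cor:channel} can be computed to any prescribed precision in polynomial time.

The operator of Theorem~\ref{thm:main} repeats one block of size $m^{O(1)}$.
Hence $\A$ and $\A^*$ can be applied with $n\,m^{O(1)}$ arithmetic operations.
The exponent $C(\gamma)$ is very large, and the exponent $\zeta$ in Corollary~\ref{cor:square} is very small.
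We have not optimized them, and we do not propose the construction for problems of practical size.

\section{Conclusion}

We have constructed explicit rank-restricted isometries whose number of measurements is within a factor $m^\gamma$ of the optimum, for every rank, when $n\geq m^{C(\gamma)}$.
The construction uses the fact that all columns of a matrix share the span of its atoms, so that column positions can replace random seeds.
It also gives a polynomial saving for square matrices and explicit, nearly maximal violations of additivity.
Reaching $rn^{1+o(1)}$ measurements with the R-RIP for square matrices remains open, because our seeds require many more columns than rows.

\end{document}
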